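\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\ua}{\underline a}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}
\title{Convergence and Divergence of the Scenery Flow for Self-Affine Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We find all the tangent distributions at typical points of self-affine measures on $\R^d$, allowing overlaps and repeated Lyapunov exponents, under an algebraic condition satisfied by every irreducible or diagonal system. We determine exactly when the scenery flow converges, and show that its logarithmic averages converge in every case. Without the algebraic condition even these can diverge.
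\end{abstract}

\setlength{\parskip}{0.3cm} \setlength{\parindent}{0cm}

\section{Introduction}

The statistics of the magnifications of a measure around a typical point control its dimension and much of the behaviour of its projections, \cite{Hochman,HS}. It is therefore useful to know when these statistics exist. For self-similar measures they always do, by a theorem of B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu \cite{BKPW}.

Earlier work on self-affine measures concerns the plane, with one direction contracted more strongly than the other. Bedford--McMullen carpets were treated in \cite{FFS} and other separated carpets in \cite{BKPW}. Kempton \cite{Kempton} considered positive matrices, assuming strong separation and absolute continuity of projections in Furstenberg-typical directions. He proved that the scenery flow converges almost everywhere, and that the sceneries are rotated products of a slice with Lebesgue measure. Py\"or\"al\"a \cite{Py1,Py2} found related fibre and product structures in the plane without a projection condition.

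One would like to say that the scenery flow of every self-affine measure converges almost everywhere. In this article we show that this is false, even for separated, strongly irreducible systems of positive matrices, and we find what happens instead. We work in any dimension, with no separation, cone or projection condition, and Lyapunov exponents may be repeated. Our one assumption, Condition (R) of Section \ref{BlockSection}, holds whenever the matrices are completely reducible and whenever the exponents are distinct. The main result, Theorem \ref{Main}, says the following.
\begin{itemize}
\item Up to a linear map depending on the point, the scenery distribution is asymptotic to a mixture of finitely many ergodic fractal distributions. The weights behave like the times spent by a Brownian motion in certain cones, and this determines all tangent distributions.
\item The scenery flow converges if and only if certain partial dimensions do not depend on the order in which one slices the measure. Otherwise it diverges almost everywhere.
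\item The logarithmic averages of the scenery flow converge in both cases.
\end{itemize}
Theorem \ref{LogFail} shows that the last statement is false for general self-affine measures, so Condition (R) cannot simply be dropped. We do not classify the measures for which it fails.

We use the idea from \cite{BKPW} that conditioning which does not lower dimension does not change the scenery, together with the method of local entropy averages \cite{HS}. Section \ref{SliceSection} adapts the Ledrappier--Young theory of \cite{FengHu,BK,Feng}. Our product theorem is an analogue for sceneries of the asymptotic product structure of \cite{BPS}, and the use of martingales to reduce a multiple ergodic average to a tail factor goes back to \cite{DL}. Logarithmic averages of this kind appear in the order-three densities of Bedford and Fisher \cite{BF}.

\subsection{The Scenery Flow}

Write $X$ for the closed unit ball and $\dist$ for the Prokhorov metric. If $0\in\supp\lambda$, we obtain $S_t\lambda$ by dilating $\lambda$ by $e^t$, restricting to $X$ and normalising. Doing this about a point $x$ gives $S_{t,x}\lambda$. We put
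\[
\langle\mu\rangle_{T,x}=\frac1T\int_0^T\delta_{S_{t,x}\mu}\,dt .
\]
The weak$^*$ accumulation points as $T\to\infty$ are the \emph{tangent distributions} at $x$. If there is only one, the scenery flow \emph{converges} at $x$ and $\mu$ \emph{generates} the limit. For an $S_t$-invariant distribution $P$ and $g\in GL_d(\R)$, let $gP$ be the law of $S_s(g\lambda)$, where $\lambda$ has law $P$ and $e^{-s}X\subset gX$. It does not depend on $s$.

A \emph{fractal distribution} is an invariant distribution with the quasi-Palm property. We need only the following facts from \cite[Section 1]{Hochman}. At almost every point of any measure, all tangent distributions are fractal distributions, and if there is only one then it determines the local dimension. Linear images and typical ergodic components of fractal distributions are fractal distributions.

For a function of $t\geq0$ set $\|F\|_B=\limsup_{T\to\infty}\frac1T\int_0^T|F(t)|\,dt$. We say that a path $z_t$ in a compact metric space \emph{equidistributes locally} for $P$ if, for all continuous $f$,
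\begin{equation}\label{Local}
\lim_{L\to\infty}\Big\|\frac1L\int_t^{t+L}f(z_v)\,dv-\int f\,dP\Big\|_B=0 .
\end{equation}
This implies ordinary equidistribution. Three elementary lemmas about sceneries are kept for the appendix.

\section{A First Example}\label{ExampleSection}

Let $\mu$ be the self-affine measure with equal weights for the maps
\[
T_0(x,y)=\Big(\frac x2,\frac y4\Big),\qquad T_1(x,y)=\Big(\frac{x+3}4,\frac{y+1}2\Big).
\]
Both coordinate projections are strongly separated self-similar measures of dimension $2/3$, and $\mu$ also has dimension $2/3$. The logarithm of the ratio of width to height of the $n$th level rectangle around a typical point performs a symmetric random walk.

A small ball sees boundedly many rectangles whose longer side is comparable to its radius. While the walk is large and positive these are nearly horizontal segments, and we see the scenery of the first projection. While it is large and negative we see the scenery of the second projection, placed vertically. The proportion of time for which the walk is positive has no limit, and is asymptotically distributed according to the arcsine law. This suggests the following result, which is a case of Corollary \ref{Planar}.

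\begin{prop}
There are ergodic fractal distributions $P_1$ and $P_2$, carried by measures on the horizontal and vertical axes respectively, such that at $\mu$-almost every point the set of tangent distributions is the nontrivial segment $\{wP_1+(1-w)P_2:0\le w\le1\}$.
\end{prop}

In general several subspaces compete to be the most contracted. We show that at each scale the scenery is a product with one factor for each subspace, and that the current ranking decides which slices and projections of $\mu$ supply the factors.

\section{Conformal Blocks and the Furstenberg Measure}\label{BlockSection}

Let $T_i(x)=A_ix+d_i$, $i\in\Lambda$, be finitely many invertible affine contractions of $\R^d$ and let $(p_i)$ be a positive probability vector. Give $\Sigma=\Lambda^{\mathbb N}$ the Bernoulli measure, and let $\mu$ be its image under $\pi(\ua)=\lim_nT_{a_1}\cdots T_{a_n}(0)$. This measure is exact dimensional \cite{Feng}. By Lyapunov exponents we mean the positive rates of exponential decay of the singular values of $A_{a_1}\cdots A_{a_n}$. An action is \emph{completely reducible} if it is a direct sum of irreducible actions.

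{\bf Condition (R):} For each Lyapunov exponent $\chi$ there are subspaces $U'_\chi\subset U_\chi$, invariant under all $A_i$, such that the action on $U_\chi/U'_\chi$ is completely reducible and $\chi$ has the same multiplicity there as on $\R^d$.

For completely reducible matrices take $U_\chi=\R^d$ and $U_\chi'=0$. For an exponent of multiplicity one take a composition factor. We assume (R) until the end of Section \ref{FullSection}.

Let $\bar A_i$ be the action of $A_i$ on $\bigoplus_\chi U_\chi/U'_\chi$, and let $G$ be the Zariski identity component of the algebraic group generated by the $\bar A_i$. It is reductive. Fix a large integer $n_0$, and cut $\ua$ into words at every $n_0$th time $n$ for which $\bar A_{a_1}\cdots\bar A_{a_n}\in G$. The words $\omega_1,\omega_2,\dots$ are independent and identically distributed. Their lengths have an exponential moment, their entropy is finite, and their matrices generate a Zariski dense subsemigroup of $G$.

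We treat these words as letters and form the two-sided Bernoulli shift $(\Omega,\PP,\sigma)$. Let $\F_n$ be generated by the $\omega_i$ with $i\le n$. The \emph{past} is $(\omega_i)_{i\leq 0}$. The \emph{future} $(\omega_i)_{i\geq1}$ is identified with $\ua$, and $x=x(\omega)=\pi(\ua)$.

\begin{prop}\label{Blocks}
There are an orthogonal decomposition $\R^d=E_1\oplus\dots\oplus E_m$, a measurable $g:\Omega\to GL_d(\R)$ and an $\F_1$-measurable map $D=\bigoplus_je^{-r_j}O_j$ with the following properties. Each $O_j$ is an orthogonal map of $E_j$, and $r_j\geq1$ has an exponential moment. Writing
\[
\chi_j=\E r_j,\qquad R_j(n)=\sum_{i<n}r_j\circ\sigma^i,\qquad D_n=D\,(D\circ\sigma)\cdots(D\circ\sigma^{n-1}),
\]
we have:
\begin{enumerate}
\item $A_{\omega_1}g(\sigma\omega)=g(\omega)D(\omega)$.
\item Let $\mathcal U$ be the group of linear maps $u$ with $(u-1)E_j\subset\bigoplus_{\chi_l>\chi_j}E_l$ for all $j$. Then $g\in g_0\,\mathcal U$ for some $\F_0$-measurable $g_0$.
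\item If $\omega,\omega'$ have the same future and independent pasts, then $D_n(\omega)D_n(\omega')^{-1}$ converges almost surely in $GL_d(\R)$.
\item On an extension of $\Omega$ there is a centred, possibly degenerate, Brownian motion $\B$ in $\R^m$ with $R_j(n)=n\chi_j+\B_j(n)+o(n^{1/3})$ almost surely. If $j\ne l$ and $\chi_j=\chi_l$, then $\B_j-\B_l$ has positive variance.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G=K\exp(\mathfrak a)N$ be an Iwasawa decomposition, $M$ the centraliser of $\mathfrak a$ in $K$, and $K/M$ the flag variety. We use three facts about Zariski dense random walks with an exponential moment, \cite[Chapters 10, 11 and 13]{BQ}.
\begin{itemize}
\item There is an $\F_0$-measurable flag $\theta$ with $\theta(\sigma\omega)=\bar A_{\omega_1}^{-1}\theta(\omega)$. Its law is the Furstenberg measure $\mu_F$.
\item The walk contracts a small power of the metric on $K/M$ exponentially in mean. Its Markov operator has a spectral gap on a space of H\"older functions, on which the Fourier perturbations by the Iwasawa cocycle vary continuously.
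\item The mean of the Iwasawa cocycle lies in the open Weyl chamber.
\end{itemize}

Choose a section $\kappa:K/M\to K$ by patching smooth sections over finitely many balls. For almost every choice of radii, the $\epsilon$-neighbourhood of their boundaries has $\mu_F$-measure $O(\epsilon)$. The element $\kappa(\theta(\omega))^{-1}\bar A_{\omega_1}\kappa(\theta(\sigma\omega))$ lies in $M\exp(\mathfrak a)N$. Let $D(\omega)$ be its component in $M\exp(\mathfrak a)$. For an $M$-invariant inner product, $D$ acts on each weight space of $\mathfrak a$ as a similarity with ratio $e^{-r}$, where $r$ is the weight evaluated on the Iwasawa cocycle of $\bar A_{\omega_1}^{-1}$. For $n_0$ large, $r\geq1$. For each $\chi$, take as blocks $E_j$ the weight spaces of $U_\chi/U'_\chi$ with $\E r=\chi$, and identify their sum with $\R^d$.

Let $V_\chi(\omega)$ be the Oseledets spaces in $\R^d$. The sums $V_{\ge\chi}$ and $V_{>\chi}$ are $\F_0$-measurable, being defined by the decay of $A_{\omega_{-n}}\cdots A_{\omega_0}v$. Use bars for the corresponding spaces in $U_\chi/U'_\chi$. By the third fact, $N$ changes a weight vector only by vectors with strictly larger $\E r$. Thus $\kappa(\theta)$ identifies $\bigoplus_{\chi_j=\chi}E_j$ with $\bar V_{\ge\chi}/\bar V_{>\chi}$, and the cocycle on this quotient becomes $D$. By (R) there are natural isomorphisms
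\[
\bar V_{\ge\chi}/\bar V_{>\chi}\cong(V_{\ge\chi}\cap U_\chi)/(V_{>\chi}\cap U_\chi)\cong V_{\ge\chi}/V_{>\chi}\cong V_\chi .
\]
Composing them defines $g$ and gives (1). Only the last isomorphism depends on the future. Replacing $V_\chi$ there by $V_{\ge\chi}\cap V_{>\chi}^\perp$ defines $g_0$ and gives (2).

In (3), the flags $\theta(\sigma^n\omega)$ and $\theta(\sigma^n\omega')$ approach each other exponentially fast. By Borel--Cantelli they are eventually in the same piece of the section, and $\omega_n$ has length $O(\log n)$. So the distances between $D(\sigma^n\omega)$ and $D(\sigma^n\omega')$ in a bi-invariant Riemannian metric on $M\exp(\mathfrak a)$ are summable, which gives (3).

The second fact and Gou\"ezel's invariance principle \cite[Section 2]{Gouezel}, which allows any error exponent above $1/4$ when all moments are finite, give the Brownian motion. Suppose that $r_j-r_l$ has zero mean and zero asymptotic variance. Solving the Poisson equation writes it as a martingale difference plus $\phi(\theta(\omega))-\phi(\theta(\sigma\omega))$, and the martingale difference must vanish. Rescaling $g$ and $g_0$ on $E_l$ by an $\F_0$-measurable factor then makes $r_l=r_j$, and we merge the two blocks. After all such mergers (4) holds.
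\end{proof}

The block $E_j$ reaches scale $e^{-t}$ at the stopping time
\[
n_j(t)=\min\{n\geq0:R_j(n)\ge t\}.
\]
The value $n\geq 1$ is taken on an interval of length $r_j(\sigma^{n-1}\omega)$. So the ergodic theorem gives the following \emph{sampling principle}: if an event has small probability, then almost surely $\sigma^{n_j(t)}\omega$ lies in it only for a set of $t$ of small upper density. The same is true along arithmetic progressions of $t$. In particular $R_j(n_j(t))-t$ is bounded outside a set of small upper density.

Define an order $\tau_\B(t)$ on $\{1,\dots,m\}$ by placing $l$ before $j$ if $\chi_l>\chi_j$, or if $\chi_l=\chi_j$ and $\B_l(t/\chi_j)>\B_j(t/\chi_j)$. Let $\mathcal O$ be the set of orders which $\tau_\B(1)$ takes with positive probability, and let $I_j^\tau$ be the set of predecessors of $j$ in $\tau$. Define a random probability vector $W$ by
\[
W_\tau=\int_0^1 1\{\tau_\B(t)=\tau\}\,dt,\qquad\tau\in\mathcal O .
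\]
Let $\tau(t)\in\mathcal O$ be the order in which the numbers $n_j(t)$ strictly increase, or a fixed element of $\mathcal O$ if there is no such order. Let $w_\tau(T)$ be the proportion of $t\in[0,T]$ with $\tau(t)=\tau$.

\begin{lemma}\label{Orders}
Almost surely, for each $L$ and all $t$ outside a set of density zero, the intervals $[n_j(t-L),n_j(t+L)]$ are disjoint and $\tau(t)=\tau_\B(t)$ is the order in which they occur. The vector $w(T)$ converges in law to $W$. Almost surely its set of accumulation points is the support of the law of $W$, and $\frac1{\log T}\int_1^Tw(t)\frac{dt}t\to\E W$.
\end{lemma}

\begin{proof}
We have $R_j(n_j(t))=t+O(\log t)$ and $n_j(t)=t/\chi_j+O(t^{0.6})$. Proposition \ref{Blocks}(4) and the usual bound on Brownian increments give
\[
\chi_jn_j(t)=t-\B_j(t/\chi_j)+o(t^{1/3}).
\]
For $j\neq l$ with $\chi_j=\chi_l$, the expected proportion of $t\in[2^i,2^{i+1}]$ with $|\B_j-\B_l|(t/\chi_j)\le t^{1/3}$ is $O(2^{-i/6})$. This is summable, and the first statement follows. Hence $w(T)$ is asymptotic to the vector of occupation proportions of $\tau_\B$ on $[0,T]$. By Brownian scaling that vector is a stationary ergodic function of $\log T$, which gives the rest.
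\end{proof}

\section{Sliced Measures}\label{SliceSection}

Call $I\subset\{1,\dots,m\}$ \emph{admissible} if $j\in I$ and $\chi_l>\chi_j$ imply $l\in I$. Admissible sets are closed under unions and intersections. For such $I$ the space $E_I=\bigoplus_{j\in I}E_j$ is $\mathcal U$-invariant, so $V_I=gE_I$ is $\F_0$-measurable. Let $\xi_I$ be the orthogonal projection of $x$ to $V_I^\perp$, and put
\[
\C_I=\F_0\vee\sigma(\xi_I),\qquad H_I=H(\omega_1\mid\C_I).
\]
Equivariance of $V_I$ gives $\F_n\vee\C_I=\sigma^{-n}\C_I$ for $n\geq0$.

A \emph{step} is a pair $(I,j)$ with $j\notin I$ such that $I$ and $J=I\cup\{j\}$ are admissible. Choose $\omega'$ from the conditional law $\PP(\,\cdot\mid\C_J)(\omega)$, and let $\nu_{I,j}(\omega)$ be the law of the $E_j$-component of
\[
g(\omega)^{-1}\big(x(\omega')-x(\omega)\big).
\]
Thus we slice $\mu$ along $x+V_J$, project along $V_I$, and centre the result at $x$. Since $\chi_l\geq\chi_j$ for $l\in J$, nothing changes if $g$ is replaced by an element of $g\,\mathcal U$. When the step is understood we write $\nu$ or $\nu_\omega$. Conditioning on $\F_n$ as well replaces $\nu_\omega$ by $D_n(\omega)\nu_{\sigma^n\omega}$. For $n=n_j(t)$ we call this measure $\nu^{[t]}$.

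The next two lemmas use standard arguments, compare \cite{FengHu,Feng}. We give them because our blocks may be smaller than the Oseledets spaces.

\begin{lemma}\label{SliceDim}
Almost surely $\nu_{I,j}$ has local dimension $\gamma(I,j)=(H_J-H_I)/\chi_j$ at the origin.
\end{lemma}

\begin{proof}
Let $e^{-\phi_I}$ be the conditional probability, given $\C_I$, of the observed letter $\omega_1$. Let $e^{-\phi_\rho}$ be the probability that $\omega'_1=\omega_1$ in the construction above, given that the $E_j$-component has norm at most $\rho$. The Besicovitch differentiation theorem gives $\phi_\rho\to\phi_I$ as $\rho\to0$. The maximal inequality gives $\PP(\omega_1=a,\ \sup_\rho\phi_\rho>s)\le\min\{\PP(\omega_1=a),Ce^{-s}\}$, so $\sup_\rho\phi_\rho$ is integrable. Computing a joint probability in two ways,
\[
e^{-\phi_\rho(\omega)}\nu_\omega(\rho X)=e^{-\phi_J(\omega)}\nu_{\sigma\omega}(\rho e^{r_j(\omega)}X).
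\]
With $\rho_i=e^{R_j(i)-R_j(n)}\le e^{i-n}$ it follows that
\[
\log\nu_{\sigma^n\omega}(X)-\log\nu_\omega(e^{-R_j(n)}X)=\sum_{i<n}(\phi_J-\phi_{\rho_i})(\sigma^i\omega).
\]
By Maker's ergodic theorem this is $n(H_J-H_I)+o(n)$. The first term on the left is bounded along a sequence of $n$ of positive density, and monotonicity in the radius completes the proof.
\end{proof}

For $\tau\in\mathcal O$ write $\gamma_j^\tau=\gamma(I_j^\tau,j)$ and $\nu^\tau=\prod_j\nu_{I_j^\tau,j}$. We have $0\leq\gamma^\tau_j\leq\dim E_j$. The sum $\sum_j\gamma_j^\tau$ telescopes over blocks with equal exponents, so it does not depend on $\tau$. Let $[\xi]_T$ denote the cube of a grid of side $e^{-T}$ which contains $\xi$.

\begin{lemma}\label{LY}
If $I$ is an initial segment of $\tau$, then $H([\xi_I]_T\mid\F_0)\le T\sum_{j\notin I}\gamma_j^\tau+o(T)$. In particular $\dim\mu\le\sum_j\gamma_j^\tau$.
\end{lemma}

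\begin{proof}
All entropies are conditioned on $\F_0$. It suffices to show, for each step, that $H([\xi_I]_T\mid[\xi_J]_T)\le T\gamma(I,j)+o(T)$. With $n=\lfloor(1-\epsilon)T/\chi_j\rfloor$, this entropy is at most
\[
H([\xi_I]_T\mid[\xi_J]_T,\F_n)+\sum_{i<n}H(\omega_{i+1}\mid[\xi_J]_T,\F_i)-H(\omega_1\cdots\omega_n\mid\xi_I).
\]
The last entropy equals $nH_I$.

Let $x'\in T_{\omega_1}\cdots T_{\omega_i}(\supp\mu)$ project to the cube $[\xi_J]_T$. Then $g(\omega)^{-1}(x'-x)$ is $D_ig(\sigma^i\omega)^{-1}$ applied to a bounded vector, and its components outside $J$ are $O_\omega(e^{-T})$. Taking $i=n$, we see that with probability tending to one, $\F_n$ and $[\xi_J]_T$ locate $\xi_I$ to within $e^{-(1-2\epsilon)T}$. So the first entropy is at most $2d\epsilon T+o(T)$.

Since $\chi_l\le\chi_j$ for $l\notin J$, we also see that $\F_i$ and $[\xi_J]_T$ locate $\xi_J\circ\sigma^i$ with an error which tends to zero in probability, uniformly for $i<n$. Approximating $\sigma(\xi_J)$ by finite partitions with null boundaries and using Fano's inequality, each term of the sum is at most $H_J+o(1)$. Now let $\epsilon\to0$.
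\end{proof}

\section{Predicting Digits and the Product Structure}

We compare sceneries by asking how well different measures predict the next digit of a point. The norm on probability vectors is the $\ell^1$ norm.

\begin{lemma}\label{Predict}
Let $(\G_k)$ be a filtration. Let $Z_k$ be $\G_{k+1}$-measurable with values in a fixed finite set, and let $q_k$ be its law given $\G_k$. Let the probability vectors $\hat p_k$ and weights $c_k\in\{0,1\}$ be $\G_k$-measurable, and let $p_k$ be any random probability vectors. Then almost surely
\[
\limsup_{n\to\infty}\frac1n\sum_{k<n}c_k\Big(\tfrac12\|p_k-q_k\|^2-\log\frac{q_k(Z_k)}{p_k(Z_k)}\Big)\le e(\eta),
\]
where $\eta$ is the upper density of $\{k:c_k=1,\ p_k\ne\hat p_k\}$. The function $e$ depends only on the finite set, and $e(\eta)\to e(0)=0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Let the set have $N$ elements, and put $p^\epsilon=(1-\epsilon)p+\epsilon/N$ for rational $0<\epsilon<1/2$. The variables $\log(q_k(Z_k)/\hat p^\epsilon_k(Z_k))$ have bounded conditional second moments. By Pinsker's inequality their conditional means are at least $\frac12\|\hat p_k-q_k\|^2-4\epsilon$. Apply the strong law for martingales. Changing $\hat p_k$ to $p_k$ alters a term by at most $2+\log(N/\epsilon)$, and $\log p_k\le\log p_k^\epsilon+2\epsilon$. So we may take $e(\eta)=\inf_\epsilon\{6\epsilon+\eta(2+\log(N/\epsilon))\}$.
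\end{proof}

Take an integer $b\ge2$, and let $\beta=\log b$, $s\in[0,\beta)$, $v\in[0,1)^d$ and $t_k=s+k\beta$. In orthonormal coordinates adapted to the blocks, the cubes of level $k$ are the sets $e^{-s}(v+b^{-k}(z+[0,1)^d))$ with $z\in\mathbb Z^d$. A \emph{frame} is a map $h=g_0u$ with $u$ in a fixed countable dense subset of $\mathcal U$. Frames depend only on the past, and they approximate $g(\omega)$ arbitrarily well.

Given a frame, let $y=h^{-1}x$. Let $Q_k=\prod_jQ^j_k$ be the level $k$ cube containing $y$, and let the digit $Z_k=(Z_k^1,\dots,Z_k^m)$ record the position of $Q_{k+1}$ in $Q_k$. For almost every $(s,v)$, almost surely and for every frame, the relative position of $y$ in $Q_k$ equidistributes and is eventually at least $k^{-2}$ from the boundary. We use such grids, so local dimensions at $y$ can be computed with the cubes $Q_k$.

For a step $(I,j)$ let $q_k=q_k^{I,j}$ be the law of $Z_k^j$ given $\C_J$ and $Q_k^j$. Let $q_{i,k}=q_{i,k}^{I,j}$ be its law given $\F_{n_j(t_i)}$ in addition. These are the digit laws of $\nu$ and $\nu^{[t_i]}$, translated to $y^j$. By telescoping and Lemma \ref{SliceDim},
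\begin{equation}\label{Telescope}
-\frac1n\sum_{k<n}\log q_k(Z_k^j)\to\beta\gamma(I,j).
\end{equation}

\begin{prop}\label{Compare}
Let $(I,j)$ and $(I',j)$ be steps with $I\subset I'$. Then $\gamma(I,j)\le\gamma(I',j)$. If equality holds, then $\|\dist(S_t\nu_{I,j},S_t\nu_{I',j})\|_B=0$ almost surely. If $\gamma(I,j)=\dim E_j$, then the same holds with Lebesgue measure on a ball in place of $\nu_{I',j}$.
\end{prop}

\begin{proof}
Use Lemma \ref{Predict} with $\G_k=\C_J\vee\sigma(Q_k^j)$, taking $p_k=\hat p_k$ to be $q_k^{I',j}$ or the uniform vector. Then apply \eqref{Telescope} and Lemma \ref{Cubes}.
\end{proof}

Next we show that the scenery of a slice hardly changes if we reveal the letters belonging to much larger scales. This is how we deal with overlaps.

\begin{prop}\label{Forget}
For each step, almost surely
\[
\lim_{L\to\infty}\Big\|\frac1L\int_0^L\dist\big(S_t\nu,S_t\nu^{[t-a]}\big)\,da\Big\|_B=0 .
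\]
\end{prop}

\begin{proof}
Fix $b$ and $\epsilon>0$, and write $\gamma=\gamma(I,j)$ and $n=n_j(t_i)$. By the sampling principle and Lemma \ref{SliceDim}, there is a constant $C$, independent of the frame, such that the following hold outside a set of $i$ of upper density $\epsilon$:
\begin{itemize}
\item $Q_i^j$ contains the ball of radius $e^{-t_i}/C$ about $y^j$, and $R_j(n)\le t_i+C$;
\item $\nu_{\sigma^n\omega}(C^{-1}X)\ge C^{-1}$, and $\nu_{\sigma^n\omega}(\rho X)\le C\rho^{\gamma-\epsilon/(2\beta)}$ for $\rho\le1$.
\end{itemize}
For these $i$, and all large $K$,
\begin{equation}\label{Lower}
-\frac1K\sum_{k=i}^{i+K-1}\log q_{i,k}(Z_k^j)=\frac1K\log\frac{\nu^{[t_i]}(Q_i^j-y^j)}{\nu^{[t_i]}(Q^j_{i+K}-y^j)}\ge\beta\gamma-\epsilon .
\end{equation}
For the other $i$ the left side is nonnegative.

Write $\Av_K=\limsup_n\frac1{nK}\sum_{i<n}\sum_{k=i}^{i+K-1}$. For each $0\le a<K$, apply Lemma \ref{Predict} to the digits $Z^j_{i+a}$, the predictions $q_{i+a}$ and the filtration
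\begin{equation}\label{Filtration}
\G_i=\C_J\vee\F_{n_j(t_i)}\vee\sigma(Q^j_{i+a}).
\end{equation}
Averaging over $a$ and using \eqref{Telescope} and \eqref{Lower} gives
\begin{equation}\label{qq}
\Av_K\|q_{i,k}-q_k\|^2=O_b(\epsilon)
\end{equation}
for all large $K$, uniformly in the frame. By Lemma \ref{Cubes} it follows that
\[
\limsup_{K\to\infty}\Big\|\frac1K\sum_{t-K\beta<t_i\le t}\dist\big(S_t\nu,S_t\nu^{[t_i]}\big)\Big\|_B
\]
is as small as we wish for a suitable $b$, uniformly in $s$. Averaging over $s\in[0,\beta)$ turns the sum into the integral in the statement, with $L=K\beta$. Fatou's lemma finishes the proof.
\end{proof}

\begin{theorem}\label{Product}
We have $\dim\mu=\sum_j\gamma_j^\tau$ for every $\tau\in\mathcal O$, and almost surely
\[
\big\|\dist\big(S_{t,x}\mu,\ S_t(g\nu^{\tau(t)})\big)\big\|_B=0 .
\]
\end{theorem}

\begin{proof}
Fix $b$ and $\epsilon$, then $K$ as in \eqref{Lower} and \eqref{qq}, and then a frame $h$. Let $p_k$ be the law of $Z_k$ given $\F_0$ and $Q_k$. Take any total order $\prec$ on the blocks, and let $p^j_k$ be the law of $Z^j_k$ given $\F_0$, $Q_k$ and the digits $Z_k^l$ with $l\prec j$. Exact dimensionality gives
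\begin{equation}\label{Chain}
-\frac1n\sum_{k<n}\sum_j\log p_k^j(Z_k^j)=-\frac1n\sum_{k<n}\log p_k(Z_k)\to\beta\dim\mu .
\end{equation}
We bound the terms of this sum using a different filtration for each step.

Fix a step $(I,j)$ and $0\le a<K$. Put $k=i+a$ and $n=n_j(t_i)$, and use the filtration \eqref{Filtration}. Let $c_i$ be the indicator of the event that $\{l:n_l(t_i)<n\}=I$, which is $\G_i$-measurable. We claim that when $c_i=1$ we can usually guess $p_k^j$ from $\G_i$.

The vector $p^j_k$ is determined by the past, $Q_k^j$ and the cubes $Q_{k+1}^l$ with $l\ne j$. For $l\notin J$ the coordinate $y^l$ is known exactly. For $l\in I$ we use in its place the corresponding coordinate of $h^{-1}\hat x$, where $\hat x=\E(x\mid\C_J\vee\F_n)$. This defines a $\G_i$-measurable guess $\hat p^j_k$, chosen arbitrarily if the guessed cubes have no mass.

Both $x$ and $\hat x$ lie in $x+V_J$ and in the convex hull of $T_{\omega_1}\cdots T_{\omega_n}(\supp\mu)$. Therefore
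\[
g(\omega)^{-1}(\hat x-x)=D_nz,\qquad z\in E_J,\quad |z|\le\|g(\sigma^n\omega)^{-1}\|\operatorname{diam}\supp\mu .
\]
Outside a set of $i$ of small upper density we have $|z|\le C$. Always $R_j(n)\ge t_i$. By Lemma \ref{Orders}, for any $L$ we have $R_l(n)\ge t_i+L$ for all $l\in I$, at all $i$ with $c_i=1$ outside a set of density zero. At the remaining $i$, the $E_I$-component of $h^{-1}(\hat x-x)$ has norm at most
\[
C\big(\|h^{-1}g(\omega)-1\|+e^{-L}\big)e^{-t_i}.
\]
Since $K$ is fixed and the position of $y$ in $Q_{k+1}$ equidistributes, the upper density of wrong guesses tends to zero as $h\to g(\omega)$. This proves the claim.

Apply Lemma \ref{Predict}, sum over steps and average over $a$. Abbreviate $q^{I,j}$ with $I=I_j^{\tau(t_k)}$ to $q^{(j)}$, noting that $\tau(t_i)=\tau(t_k)$ outside a set of density zero. From \eqref{Lower} and \eqref{Chain}, for all frames close enough to $g(\omega)$,
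\[
\tfrac12\Av_K\sum_j\|p_k^j-q_{i,k}^{(j)}\|^2\le\beta\Big(\dim\mu-\sum_j\gamma_j^\tau\Big)+O_b(\epsilon).
\]
With Lemma \ref{LY} this proves the dimension formula. With \eqref{qq} it shows that the upper Ces\`aro mean of $\|p_k^j-q_k^{(j)}\|$ tends to zero as $h\to g(\omega)$.

This holds for every $\prec$. Putting $j$ first, it holds for the $j$th marginal $\bar p^j_k$ of $p_k$. So $\|p_k^j-\bar p_k^j\|$ is small in mean for any $\prec$. Replacing the factors of $p_k$ by marginals one at a time gives
\[
\Big\|p_k-\bigotimes_j\bar p_k^j\Big\|\le\sum_j\E\big(\|p_k^j-\bar p_k^j\|\ \big|\ \F_0,Q_k\big),
\]
and by the strong law for martingales the conditional expectations do not affect Ces\`aro means. Thus the upper mean of $\|p_k-\bigotimes_jq_k^{(j)}\|$ tends to zero as $h\to g(\omega)$, for every $b$. By Lemma \ref{Cubes} so does $\|\dist(S_{t,x}\mu,S_t(h\nu^{\tau(t)}))\|_B$, and Lemma \ref{Continuity} lets us replace $h$ by $g(\omega)$.
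\end{proof}

\section{The Sliced Scenery Flow}

Each factor of $\nu^\tau$ reads the same sequence $\omega$ at its own speed. The ergodic theorem for a product of flows says nothing about such diagonal starting points. We get around this by showing that the part of each factor which can be predicted far in advance is almost periodic.

Fix a block and drop its index. Let $\Gamma$ be the group of its linear similarities $e^tO$, and let $\mathcal Z$ be the quotient of $\Omega\times\Gamma$ under $[\omega,\ell]=[\sigma\omega,\ell D(\omega)]$. We identify $\mathcal Z$ with the fundamental domain
\[
\{(\omega,e^tO):-r(\sigma^{-1}\omega)<t\le0\},
\]
carrying the normalised product of $\PP$ and Haar measure. Left multiplication by $\Gamma$ preserves this measure. Multiplication by $e^t$ is a flow $\Phi_t$, which is a compact extension of an ergodic suspension flow.

Let $\mathcal A_0$ be generated by $\ell$ and the past, in the fundamental domain. The $\sigma$-algebras $\mathcal A_t=\Phi_t^{-1}\mathcal A_0$ increase to the whole $\sigma$-algebra. Their intersection $\mathcal A_{-\infty}$ is $\Gamma$-invariant.

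\begin{lemma}\label{Tail}
Let $\psi$ be bounded and $\mathcal A_{-\infty}$-measurable. Up to null sets, the function $t\mapsto\psi[\omega,e^tO]$ depends only on $O$ and the past. For almost every $(\omega,O)$ it is a $\|\cdot\|_B$-limit of trigonometric polynomials.
\end{lemma}

\begin{proof}
The first statement holds because every $\psi\circ\Phi_t$ is $\mathcal A_0$-measurable. For the second it is enough, by the ergodic theorem, to show that $\psi$ lies in the closed span of the eigenfunctions. Equivalently, its orbit should be precompact in $L^1$. Convolving over $\Gamma$, we may assume that the functions $\Psi_\omega(\ell)=\psi[\omega,\ell]$ are uniformly Lipschitz for a bi-invariant metric. They depend only on the past.

Let $c\in\Gamma$ act on functions by $(c\cdot\Psi)(\ell)=\Psi(\ell c)$, so that $\Psi_\omega=D_n(\omega)\cdot\Psi_{\sigma^n\omega}$. The action preserves the seminorm $|\Psi|_*=\|\int|\Psi(e^tO)|\,dO\|_B$. Write $\equiv$ for equality in this seminorm.

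Take $\omega,\omega'$ as in Proposition \ref{Blocks}(3), with $c_n=D_n(\omega)D_n(\omega')^{-1}\to c$. Then
\[
\Psi_\omega(\ell)-\Psi_{\omega'}(\ell c_n)=(\Psi_{\sigma^n\omega}-\Psi_{\sigma^n\omega'})(\ell D_n(\omega)).
\]
Let $\ell=e^tO$ and $n=n(t)$. Outside a set of $t$ of small upper density, $\ell D_n(\omega)$ lies in a fixed compact set, and $\sigma^n\omega$ and $\sigma^n\omega'$ lie in a compact set on which, by Lusin's theorem, $\omega\mapsto\Psi_\omega$ is continuous for locally uniform convergence. The distance from $\sigma^n\omega$ to $\sigma^n\omega'$ tends to zero. Hence $\Psi_\omega\equiv c\cdot\Psi_{\omega'}$.

Fixing a typical past for $\omega'$, we obtain one function $\Psi$ with $\Psi_\omega\equiv c(\omega)\cdot\Psi$ almost surely. So $c(\omega)^{-1}D_n(\omega)c(\sigma^n\omega)$ fixes $\Psi$ up to $\equiv$. By recurrence this element is a strict contraction for some $n$, and then it generates a cocompact subgroup of $\Gamma$. The orbit $\Gamma\cdot\Psi$ is therefore compact for $|\cdot|_*$. Finally the ergodic theorem gives $\|\psi\circ\Phi_a-\psi\circ\Phi_{a'}\|_1=|e^a\cdot\Psi-e^{a'}\cdot\Psi|_*$.
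\end{proof}

\begin{theorem}\label{Joint}
Let $\tau\in\mathcal O$ and $\nu_j=\nu_{I_j^\tau,j}$. Almost surely the path $(S_t\nu_1,\dots,S_t\nu_m)$ equidistributes locally for a distribution which depends only on the past.
\end{theorem}

\begin{proof}
Rotations commute with $S_t$, so we may replace each $\nu_j$ by its image under a fixed Haar-typical rotation $O$. By the Stone--Weierstrass theorem it suffices to treat countably many products $\prod_jF_j(t)$, where $F_j(t)=f_j(S_tO\nu_j)$ and $f_j$ is continuous.

Consider one factor. On the fundamental domain put $\varphi_a(\omega,\ell)=f_j(S_a\ell\nu_\omega)$. For $t\geq a$,
\[
f_j\big(S_tO\nu^{[t-a]}\big)=\varphi_a[\omega,e^{t-a}O].
\]
So Proposition \ref{Forget} shows that $F_j$ is a $\|\cdot\|_B$-limit of functions $\varphi[\omega,e^tO]$ with $|\varphi|\le\|f_j\|_\infty$. By martingale convergence, such a $\varphi$ is the $L^1$ limit as $L\to\infty$ of
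\[
\E(\varphi\mid\mathcal A_{-\infty})+\big(\E(\varphi\mid\mathcal A_L)-\E(\varphi\mid\mathcal A_{-L})\big).
\]
At the point $[\omega,e^tO]$ with $t\geq L$, conditioning on $\mathcal A_{\pm L}$ means integrating out the letters after $n_j(t\pm L)$. By the ergodic theorem, $F_j$ is thus almost surely the $\|\cdot\|_B$-limit of a uniformly bounded sequence of functions $Y_j+M_j$. Here $Y_j$ is as in Lemma \ref{Tail}, and for some $L$ and all $t\geq L$,
\begin{equation}\label{MD}
M_j(t)\text{ is }\F_{n_j(t+L)}\text{-measurable},\qquad\E\big(M_j(t)\mid\F_{n_j(t-L)}\big)=0 .
\end{equation}

Property \eqref{Local} passes to $\|\cdot\|_B$-limits, so it remains to expand $\prod_j(Y_j+M_j)$. The term $\prod_jY_j$ is a limit of trigonometric polynomials. Its local averages therefore converge to a constant, which depends only on the past.

Any other term contains $M_j$ for $j$ in a nonempty set $\mathcal J$. For $j\in\mathcal J$, multiply the term by the indicator of the event that $n_l(t+L)<n_j(t-L)$ for all other $l\in\mathcal J$. By Lemma \ref{Orders} these indicators sum to one outside a set of density zero. The product of the indicator with all factors other than $M_j$ is $\F_{n_j(t-L)}$-measurable. So we obtain a bounded process $N(t)$ which itself satisfies \eqref{MD}.

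Values of $N$ at times more than $2L$ apart are conditionally orthogonal, and hence
\[
\E\Big(\Big|\frac1{L'}\int_t^{t+L'}N(v)\,dv\Big|\ \Big|\ \F_{n_j(t-L)}\Big)=O\big(\sqrt{L/L'}\big).
\]
The strong law for martingales, along progressions of step $L'+2L$, gives the same bound for $\|\frac1{L'}\int_t^{t+L'}N\|_B$ almost surely. It tends to zero as $L'\to\infty$.
\end{proof}

\section{The Full Scenery Flow}\label{FullSection}

Recall that the orders $\mathcal O$ and the Brownian occupation vector $W$ were built from the matrices and probabilities alone, and that $\gamma^\tau=(\gamma^\tau_j)_j$ lists the dimensions of the sliced measures taken in the order $\tau$.

\begin{theorem}\label{Main}
Let $\mu$ be a self-affine measure on $\R^d$ satisfying Condition (R). There are ergodic fractal distributions $P_\tau$, $\tau\in\mathcal O$, invertible linear maps $g(\ua)$ and probability vectors $w(T,\ua)$, converging in law to $W$, such that the following hold for almost every $\ua$, with $x=\pi(\ua)$.
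\begin{enumerate}
\item As $T\to\infty$,
\[
\langle\mu\rangle_{T,x}-\sum_{\tau}w_\tau(T,\ua)\,g(\ua)P_\tau\to0\quad\text{weak}^*.
\]
\item The tangent distributions at $x$ are exactly the mixtures $\sum_\tau w_\tau\,g(\ua)P_\tau$ with $w$ in the support of the law of $W$.
\item If $\gamma^\tau$ is the same for all $\tau\in\mathcal O$, then the $P_\tau$ all equal one distribution $P$, and $\mu$ generates $g(\ua)P$ at $x$. Otherwise the scenery flow does not converge at $x$.
\item In both cases
\[
\frac1{\log T}\int_1^T\delta_{S_{t,x}\mu}\,\frac{dt}t\to\sum_\tau\E(W_\tau)\,g(\ua)P_\tau .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a typical past, so that $g$ and $w(T)$ become functions of $\ua$. By Proposition \ref{Blocks}(3), changing the past changes each $R_j(n)$ by a bounded amount. By Lemma \ref{Orders} it therefore changes $w(T)$ by $o(1)$, so $w(T)$ still converges in law to $W$.

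By Theorem \ref{Joint} and Lemma \ref{Products}, $S_t(g\nu^\tau)$ equidistributes locally for $gP_\tau$, where $P_\tau$ is ergodic and does not depend on $\ua$. For each $L$, the order is constant on $[t,t+L]$ for all $t$ outside a set of density zero. So \eqref{Local} gives, for continuous $f$,
\[
\frac1T\int_0^T1\{\tau(t)=\tau\}\,f\big(S_t(g\nu^\tau)\big)\,dt-w_\tau(T)\int f\,d(gP_\tau)\to0 .
\]
Summing over $\tau$ and using Theorem \ref{Product} proves (1). Lemma \ref{Orders} then gives (2) and, after an integration by parts, (4). Each $gP_\tau$ is an ergodic component of positive weight in some tangent distribution, so $P_\tau$ is a fractal distribution.

For (3), suppose first that $\gamma^\tau_j=\gamma_j$ for all $\tau\in\mathcal O$. For admissible $I$ put
\[
\Delta(I)=\sum_{j\in I}\chi_j\gamma_j-(H_I-H_\emptyset).
\]
Its increment along a step is $\chi_j(\gamma_j-\gamma(I,j))$, which does not increase with $I$, by Proposition \ref{Compare}. Hence
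\[
\Delta(I\cap I')+\Delta(I\cup I')\le\Delta(I)+\Delta(I').
\]
Adding the elements of $I$ in an order $\tau\in\mathcal O$ shows likewise that $\Delta(I)\geq0$, with equality for initial segments of $\tau$. So $\Delta$ vanishes on intersections of initial segments. Taking $I=I_j^\tau\cap I_j^{\tau'}$, we get $\Delta(I)=\Delta(I\cup\{j\})=0$ and thus $\gamma(I,j)=\gamma_j$. By Proposition \ref{Compare}, the $j$th factors of $\nu^\tau$ and $\nu^{\tau'}$ both have sceneries asymptotic to that of $\nu_{I,j}$. Therefore $P_\tau=P_{\tau'}$.

Conversely, suppose that the mixtures in (2) all coincide, and fix $j$. Restricting to a small product of balls, projecting to $E_j$ and rescaling takes $P_\tau$ to the distribution $P_{I,j}$ generated by $\nu_{I,j}$, where $I=I_j^\tau$. So $\sum_\tau w_\tau P_{I_j^\tau,j}$ is constant on the support of $W$.

For $\tau\in\mathcal O$, the event that $j$ has predecessors $I_j^\tau$ in $\tau_\B(t)$ says that $\B(t/\chi_j)$ lies in a certain cone with nonempty interior in the subspace supporting $\B$. For any $\epsilon>0$, with positive probability this holds for all $t\in[\epsilon,1]$. So some $w$ in the support is carried by orders $\tau'$ with $I_j^{\tau'}=I_j^\tau$. It follows that $P_{I_j^\tau,j}$ does not depend on $\tau$. Each $\nu_{I,j}$ is a conditional measure centred at a typical point, so the distribution it generates determines its dimension. Thus $\gamma_j^\tau$ does not depend on $\tau$.
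\end{proof}

In the setting of \cite{Kempton} the two exponents are distinct, so there is one order, and the flow converges with no separation or projection condition. By Proposition \ref{Compare}, the projected factor is Lebesgue measure exactly when Furstenberg-typical projections have dimension one. For Zariski dense matrices this means $\dim\mu\geq1$, by the projection theorem of Li, Pan and Zhang \cite{LPZ}. We now make the criterion explicit in two cases with repeated exponents.

\begin{cor}\label{Planar}
Let $d=2$ and let each $A_i$ be diagonal or antidiagonal. Suppose that the Lyapunov exponents are equal, as they are whenever some $A_i$ is antidiagonal, and that the $A_i$ are not simultaneously conjugate to similarities. Let $\mu_1,\mu_2$ be the coordinate projections of $\mu$. The scenery flow converges almost everywhere if and only if
\[
\dim\mu=\dim\mu_1+\dim\mu_2 .
\]
Otherwise the tangent distributions at almost every point fill a segment with ergodic endpoints, and the position of $\langle\mu\rangle_{T,x}$ along it has the arcsine law in the limit.
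\end{cor}

\begin{proof}
The action is completely reducible and $G$ is diagonal, so we may take $g=1$. The differences $r_1-r_2$ for the two axes form an independent centred sequence. They are not identically zero, since otherwise the group would be finite modulo scalars. So the blocks are the axes, both orders occur, and $W_\tau$ has the arcsine law. By Theorem \ref{Product} the two vectors $\gamma^\tau$ are $(\dim\mu-\dim\mu_2,\dim\mu_2)$ and $(\dim\mu_1,\dim\mu-\dim\mu_1)$.
\end{proof}

\begin{cor}\label{Typical}
Fix matrices of norm less than $1/2$ and probabilities satisfying (R). For Lebesgue almost every choice of translations, the scenery flow diverges almost everywhere if and only if some exponent $\chi$ shared by at least two blocks satisfies
\[
\sum_{\chi_j<\chi}\dim E_j<\dim\mu<\sum_{\chi_j\le\chi}\dim E_j .
\]
\end{cor}

\begin{proof}
Let $\varphi^s$ be the singular value function and $\Pi$ an orthogonal projection of rank $k$. By \cite[Theorem 1.2(iv)]{FengXie}, or \cite{JPS} if $k=d$, for almost all translations the local dimension of $\Pi\mu$ at $\Pi\pi(\ua)$ is almost surely
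\[
\lim_{n\to\infty}\sup\{s\in[0,k]:\varphi^s(\Pi A_{a_1}\cdots A_{a_n})\ge p_{a_1}\cdots p_{a_n}\}.
\]
Let $I$ be an initial segment of $\tau$. By Fubini's theorem we may take $\ker\Pi=V_I$. The singular values then decay with the $k$ smallest exponents, so the limit is $\min\{k,\dim\mu\}$. Lemma \ref{LY} gives $\sum_{j\notin I}\gamma_j^\tau\ge\min\{k,\dim\mu\}$, and the reverse inequality is clear from Theorem \ref{Product}.

Thus $\gamma^\tau$ is obtained by filling the blocks to full dimension, from the last to the first, until $\dim\mu$ is used up. If there is no $\chi$ as in the statement, the result does not depend on $\tau$. If there is one, the result changes when we reverse the order of the blocks within each exponent. The reversed order lies in $\mathcal O$ because $-\B$ has the law of $\B$.
\end{proof}

For example, let $B_1=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $B_2=\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$. For small $\rho$, use each of the four matrices $\rho B_i\otimes B_j$ exactly $\lfloor\rho^{-2}\rfloor$ times, with equal weights. These matrices are positive and strongly irreducible on $\R^4$. The two tensor factors perform independent copies of one random walk with positive variance, so the middle exponent is shared by two blocks. For typical translations $\dim\mu$ is close to $2$, and an open set of translations gives strong separation. So positivity, strong irreducibility and separation together do not force convergence.

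\section{Further Comments and Open Problems}

Part (4) of Theorem \ref{Main} suggests that logarithmic averages might converge for every self-affine measure. They do not, because shears can make the relative scale of two factors drift like $\log t$.

\begin{theorem}\label{LogFail}
There is a strongly separated self-affine measure on $\R^6$ for which $\frac1{\log T}\int_1^T\delta_{S_{t,x}\mu}\frac{dt}t$ diverges at almost every $x$.
\end{theorem}

\begin{proof}
For $(i,i',i'')\in\{0,1\}^3$ let $\alpha=\frac12+i$, and define a map of $\R\times\R^2\times\R^3$ by
\[
(z,y,y')\mapsto\left(\frac{z+2i}3,\ \rho\begin{pmatrix}1&1\\0&1\end{pmatrix}y+i'e_2,\ \rho\begin{pmatrix}1&1&0\\0&\alpha&1\\0&0&1\end{pmatrix}y'+i''e_3\right),
\]
where $\rho$ is small. Use equal weights. A point of the attractor has
\[
y=\sum_{n\ge0}i'_{n+1}\rho^n(n,1),\qquad y'=\sum_{n\ge0}i''_{n+1}\rho^n(c_n,b_n,1).
\]
Here $b_n=\sum_{k<n}\alpha_1\cdots\alpha_k$ converges almost surely, and $c_n=\sum_{k<n}\zeta_k$, where $\zeta_0=0$ and $\zeta_k=1+\alpha_k\zeta_{k-1}$. For $n\ge2$ we have $n-1\le c_n\le c_{n+1}\le4c_n$.

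We first show that $c_n/(n\log n)$ converges in probability to a constant $c>0$. The stationary solution of the recursion is $\zeta_k^*=\zeta_k+\alpha_1\cdots\alpha_k\zeta_0^*$, and $\sum_k(\zeta^*_k-\zeta_k)$ is finite. Since $\E\alpha=1$ and $\log\alpha$ is nonarithmetic, Kesten's theorem \cite{Kesten} gives $\PP(\zeta_0^*>u)\sim c/u$. In particular $c_n=O(n^3)$ almost surely. Truncate at $u=n\sqrt{\log n}$, which with probability tending to one affects none of the first $n$ terms. The truncated mean is $(c+o(1))\log n$. As $\zeta_k$ is independent of $\zeta_0^*$, the truncated covariance at lag $k$ is at most
\[
\E\big[(\zeta_0^*\wedge u)(u\,\alpha_1\cdots\alpha_k\zeta_0^*)^{1/2}\big]=O(u)(\E\sqrt\alpha)^k .
\]
So the truncated sum has variance $O(nu)$, and Chebyshev's inequality applies.

Now fix a typical $x$ and large $t$. Points of the attractor within $e^{-t}$ of $x$ share its first $\lfloor t/2\rfloor$ digits $i_n$, and the later terms of the two series contribute $O(e^{-2t})$. Let $Y,Y'$ be the first coordinates of the $y$ and $y'$ components of such a point, after centring at $x$ and dilating by $e^t$.

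Up to a bounded number of digits, lying in the ball is equivalent to agreeing with $x$ in certain initial segments of the three digit sequences. Having $|Y|<\rho^A$ or $|Y'|<\rho^A$ requires $A-O(1)$ further agreements. So for a large fixed $A$, these points have $S_{t,x}\mu$-measure at most $1/20$.

If $|Y|,|Y'|\geq\rho^{A}$, let $n+1$ and $n'+1$ be the first places of disagreement in the sequences $i'$ and $i''$. Then
\[
|Y|=(1+O(\rho))\,e^tn\rho^n,\qquad|Y'|=(1+O(\rho))\,e^tc_{n'}\rho^{n'},
\]
and both $n$ and $n'$ are $(1+o(1))t/\log(1/\rho)$. By the weak law and the monotonicity of $c_n$, for $x$ in a set of measure tending to one, all these points satisfy
\[
\log|Y'/Y|=\log(c\log t)+O(\rho)\pmod{\log(1/\rho)}.
\]
Put $\eta=2\pi/\log(1/\rho)$. Let $f(\lambda)$ be the $\lambda$-integral of a continuous function of modulus at most one which equals $|Y'/Y|^{\mathrm i\eta}$ where $|Y|,|Y'|\ge\rho^A$. For $\rho$ small, we have $|f(S_{t,x}\mu)-(c\log t)^{\mathrm i\eta}|\le1/4$ with probability tending to one. On the other hand
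\[
\frac1{\log T}\int_1^T(c\log t)^{\mathrm i\eta}\,\frac{dt}t=\frac{(c\log T)^{\mathrm i\eta}}{1+\mathrm i\eta},
\]
which winds forever around a circle of radius greater than $1/2$. Passing to subsequences, almost surely the logarithmic averages of $f(S_{t,x}\mu)$ come within $1/3$ of two opposite points of this circle at arbitrarily large times.
\end{proof}

Two questions remain about systems which fail Condition (R).

{\bf Question 1:} In the plane, (R) fails only when the exponents are equal and the matrices have exactly one common invariant line. Do logarithmic averages converge for these measures?

{\bf Question 2:} The oscillation found in Theorem \ref{LogFail} disappears if one averages uniformly in $\log\log t$. Does the scenery flow of every self-affine measure converge under some iterated logarithmic average?

\section{Appendix: Three Lemmas on Sceneries}

Call a finite measure $\lambda$ \emph{tame} if $0\in\supp\lambda$ and its upper local dimension at $0$ is at most $d$. The measures $\nu_{I,j}$ and $\nu^\tau$, and $\mu$ centred at a typical point, are tame, as are their invertible linear images. For tame $\lambda$ and $a>0$, telescoping the integral gives
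\begin{equation}\label{Annulus}
\Big\|\log\frac{\lambda(e^{a-t}X)}{\lambda(e^{-a-t}X)}\Big\|_B\le2ad .
\end{equation}

\begin{lemma}\label{Continuity}
If $\lambda$ is tame and $g$ is invertible, then $\|\dist(S_th\lambda,S_tg\lambda)\|_B\to0$ as $h\to g$.
\end{lemma}

\begin{proof}
For $h$ near $g$, the map $hg^{-1}$ is near the identity and $e^{-a}X\subset gh^{-1}X\subset e^aX$. By \eqref{Annulus}, the annulus between $e^{-a-t}X$ and $e^{a-t}X$ has relative $g\lambda$-measure $O(\sqrt a)$ outside a set of $t$ of upper density $O(\sqrt a)$. Let $a\to0$.
\end{proof}

Consider a nested $b$-adic grid whose level $k$ cubes have side $e^{-t_k}$. Let $Q_k$ be the cube containing the origin, and let $\lambda[k]$ be the vector of relative masses of its subcubes of level $k+1$.

\begin{lemma}\label{Cubes}
Given $\epsilon,C>0$ there are $b$ and $\eta>0$ with the following property. Let $\lambda$ be tame, let $\|h^{\pm1}\|\le C$, and suppose that the relative position of the origin in $Q_k$ equidistributes. Then for $t\in[t_k,t_{k+1})$ outside a set of upper density $\epsilon$, every measure $\lambda'$ with $\|\lambda[k]-\lambda'[k]\|<\eta$ satisfies $\dist(S_th\lambda,S_th\lambda')<\epsilon$.
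\end{lemma}

\begin{proof}
Let $B_t=e^{-t}h^{-1}X$ and let $\epsilon'$ be small. We discard three sets of times, each of upper density at most $\epsilon'$. First, by \eqref{Annulus} for $h\lambda$, we may assume that $\lambda(B_{t-a})\le(1+\epsilon')\lambda(B_{t+a})$, where $0<a\le\epsilon'$ depends only on $\epsilon'$. Second, for large $b$ we may assume that $B_{t-a}\subset Q_k$ and that the images under $h$ of level $k+1$ cubes have diameter less than $ae^{-t}/2$. Indeed this holds unless the origin is near the boundary of $Q_k$, or $t$ is within a bounded distance of $t_k$ or $t_{k+1}$. Third, using \eqref{Annulus} with a large parameter, we may assume that $\lambda(B_t)\ge c\lambda(Q_k)$, where $c>0$ depends only on $b,C,\epsilon'$.

Take $\eta=c\epsilon'$. The level $k+1$ cubes meeting $\partial B_t$ lie in $B_{t-a}\setminus B_{t+a}$. So the normalised restrictions of $\lambda$ and $\lambda'$ to $B_t$ give them mass $O(\epsilon')$, and their masses on the other cubes differ by $O(\epsilon')$ in total. The Prokhorov distance is therefore $O(\epsilon')$.
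\end{proof}

\begin{lemma}\label{Products}
Let $\lambda_j$ be tame measures on $E_j$, and suppose that $(S_t\lambda_j)_j$ equidistributes locally for $\mathbf P$. There is an invariant ergodic distribution $P$, depending only on $\mathbf P$, such that $S_t(g\prod_j\lambda_j)$ equidistributes locally for $gP$ for every invertible $g$.
\end{lemma}

\begin{proof}
By \eqref{Annulus}, the measures in $\mathbf P$-almost every tuple have the origin in their support. For $e^{-s}X\subset gX$ let $\Theta_s((\lambda'_j)_j)=S_s(g\prod_j\lambda'_j)$, so that
\[
\Theta_s\big((S_t\lambda_j)_j\big)=S_{t+s}\Big(g\prod_j\lambda_j\Big).
\]
For all but countably many $s$, the sphere of radius $e^{-s}$ is almost surely null, and so $\Theta_s$ is continuous $\mathbf P$-almost everywhere. Property \eqref{Local} extends to bounded, almost everywhere continuous functions by squeezing them between continuous ones. Hence the product equidistributes locally for $\Theta_s\mathbf P$. This equals $gP$, where $P$ is the limit for $g=1$.

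Similarly $S_a$ is continuous $P$-almost everywhere, and so preserves $P$, for all but countably many $a$. Taking sums gives invariance for all $a$. Finally, $\lambda\mapsto\int_0^Lf(S_v\lambda)\,dv$ is continuous wherever $0\in\supp\lambda$. So \eqref{Local} says that the time averages of every continuous $f$ converge in $L^1(P)$ to a constant, and $P$ is ergodic.
\end{proof}

\end{document}
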